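\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\one}{\mathbf{1}}

\title{Pseudo-Deterministic Construction of Primes\\ Below the Square-Root Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An $N$-bit prime is easy to find by sampling, but each run finds a different one. A \emph{pseudo-deterministic} algorithm must return the same prime with high probability. Chen, Lu, Oliveira, Ren and Santhanam [FOCS 2023] achieve this in polynomial time, but only for infinitely many $N$. For algorithms that succeed on every $N$, the best known running time has been $2^{N/2+o(N)}$, attained by the deterministic method of Lagarias and Odlyzko [J.~Algorithms, 1987]. This bound is known as the square-root barrier.

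We break the barrier for pseudo-deterministic algorithms. Our main result is an unconditional algorithm that, for every $N$, outputs a canonical $N$-bit prime in time $2^{N/3+o(N)}$.

We build on an idea that Braverman, Krauthgamer, Krishnan and Sapir [ICALP 2023] used for streaming lower bounds: given reliable randomized access to a fixed Boolean function, binary search finds a canonical occurrence of the pattern ``01'', even if the function is not monotone. Our function records which partial sums of a long computation generate a prime. An occurrence of ``01'' yields a canonical prime, and if the last value is $0$, the whole computation can be completed quadratically faster.
\end{abstract}

\section{Introduction}

Few search problems show the value of randomness as clearly as finding a large prime. Primes make up a $\Theta(1/N)$ fraction of the $N$-bit integers and can be recognized in polynomial time~\cite{AKS}, so sampling finds one in time $\poly(N)$. Without randomness, the fastest known unconditional algorithm evaluates the prime-counting function by the method of Lagarias and Odlyzko~\cite{LO} and locates a prime by bisection. It takes time $2^{N/2+o(N)}$. Lowering the exponent $1/2$, the \emph{square-root barrier}, was a goal of the Polymath project reported by Tao, Croot and Helfgott~\cite{TCH}.

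Gat and Goldwasser~\cite{GG} proposed a middle ground, in which the algorithm may toss coins but its answer should not depend on them.

\begin{definition}
A randomized algorithm is \emph{pseudo-deterministic} (PD) with error $\gamma<1/2$ if for every input there is a value, called the \emph{canonical output}, that it returns with probability at least $1-\gamma$.
\end{definition}

They asked whether primes can be constructed efficiently in this sense. Oliveira and Santhanam~\cite{OS} gave a subexponential-time construction, and Chen, Lu, Oliveira, Ren and Santhanam~\cite{CLORS} gave a polynomial-time one. Both are guaranteed to succeed only on some infinite set of lengths, and promise nothing about a given $N$. To our knowledge, no PD algorithm that works for all lengths has improved on the deterministic exponent. This leaves the following question.

\begin{center}
\emph{Can a canonical $N$-bit prime be found in time $2^{(1/2-\Omega(1))N}$ for every $N$?}
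\end{center}

\subsection{Main Result: Finding Primes}

We answer this question affirmatively.

\begin{theorem}[Main Result]\label{thm:main}
There are primes $p_N\in[2^{N-1},2^N)$, one for each $N\ge2$, and a randomized algorithm that on input $N$ runs in time $2^{N/3+o(N)}$ and outputs $p_N$ with probability $1-2^{-\Omega(N)}$.
\end{theorem}

The theorem uses no unproved hypothesis. Table~\ref{tab} compares it with earlier bounds. It does not reach the polynomial time that Gat and Goldwasser asked for, and it does not break the barrier for deterministic algorithms.

\begin{table}[t]
\caption{Time needed to output an $N$-bit prime, unconditionally.}\label{tab}
\begin{center}
\begin{tabular}{|l|l|l|l|}
\hline
Algorithm & Time & Lengths & Reference\\
\hline
Randomized, output varies & $\poly(N)$ & all & folklore\\
Deterministic & $2^{N/2+o(N)}$ & all & \cite{LO}\\
Pseudo-deterministic & $2^{N^{\epsilon}}$ & infinitely many & \cite{OS}\\
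Pseudo-deterministic & $\poly(N)$ & infinitely many & \cite{CLORS}\\
Pseudo-deterministic & $2^{N/3+o(N)}$ & all & Theorem~\ref{thm:main}\\
\hline
\end{tabular}
\end{center}
\end{table}

The method is not specific to primes. For example, it gives a quadratic saving over exhaustive search for every dense set defined by a small formula.

\begin{theorem}[Formulas]\label{thm:formula}
Fix $c\ge1$. There is a PD algorithm that, given a Boolean formula of size $N^c$ on $N$ variables with at least $2^N/N^c$ satisfying assignments, outputs a canonical satisfying assignment in time $2^{N/2+o(N)}$.
\end{theorem}

\subsection{Main Technique: The Hit Testing Problem}

Our starting point is a step in the lower bound of Braverman, Krauthgamer, Krishnan and Sapir~\cite{BKKS} for PD counting in a stream. They amplify a PD counter to obtain query access to its canonical function. This function starts with $0$ and ends with $1$, but is arbitrary in between. Binary search still finds adjacent positions with values $0$ and $1$, and the positions found depend only on the function, not on the coins used to evaluate it. We construct a function for which such a pair of positions is worth a prime.

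Throughout, $Q\subseteq\{0,1\}^N$ is a \emph{dense set}: it has at least $2^N/N^c$ elements for a known constant $c$, and membership is decidable in time $\poly(N)$. The notation $O^*(\cdot)$ hides factors $2^{O(N^{2/3})}$. Section~\ref{sec:prelim} fixes a size parameter $S$, a field $\F$, a dimension $d$ and a degree bound $h$, with $|\F|^d=O^*(S)$. It also attaches to each $f:\F^d\to\F$ a list $H(f)$ of $O^*(S)$ strings of length $N$, which is easy to write down from the table of values of $f$. We say that $f$ \emph{hits} $Q$ if this list contains an element of $Q$.

\begin{definition}[Hit Testing]
Given query access to a polynomial $f:\F^d\to\F$ of total degree at most $h$, output ``hit'' if $f$ hits $Q$, and otherwise output the entire table of $f$.
\end{definition}

There is no gap in this problem. The answer must be ``hit'' even if only one string in $H(f)$ lies in $Q$. Every instance thus has exactly one correct answer, and a bounded-error algorithm for it is automatically PD.

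\subsubsection{Connection to PD Constructions}

Say that an algorithm \emph{resolves} a value $V$ if it is PD with error $2^{-N+o(N)}$, and its canonical output is either $V$ or an element of $Q$ (marked as such). When the goal is to find an element of $Q$, resolving a value is as good as computing it.

\begin{theorem}[Fast Summation]\label{thm:sum}
Let $G:\F^d\times\F^d\to\F$ be such that every column $G(\cdot,y)$ is a polynomial of total degree at most $h$. Suppose that any given row $G(x,\cdot)$ or column $G(\cdot,y)$ can be computed deterministically in time $O^*(S)$. Then the table of $\sum_yG(\cdot,y)$ can be resolved in time $O^*(S)$.
\end{theorem}

Direct summation takes time about $S^2$. Instead, let $f_k$ be the sum of the first $k$ columns, and let $F(k)$ indicate whether $f_k$ hits $Q$. If the last value of $F$ is $0$, Hit Testing returns the full sum. Otherwise binary search finds $k$ with $F(k)=0$ and $F(k+1)=1$. The first equality gives us the table of $f_k$, and one more column gives the table of $f_{k+1}$. The second equality says that the list generated by this table contains an element of $Q$.

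To prove Theorem~\ref{thm:main} we take $S\approx2^{N/3}$, and express an approximate count of primes, with additive error about $S$, through sums of this kind. Bisection on these counts leads to an interval of length about $S$ that contains a prime.

\subsubsection{An Algorithm for Hit Testing}

In the argument above, a single query to $f_k$ costs a whole row of $G$. We therefore need an algorithm that makes very few queries and runs in time nearly linear in the size of the table.

\begin{theorem}[Hit Testing Algorithm]\label{thm:hit}
Hit Testing can be solved with error $2^{-N}$ using $O^*(1)$ queries and $O^*(S)$ time.
\end{theorem}

If $f$ does not hit $Q$, then a membership test for $Q$ predicts each value of $f$ from preceding values with noticeable probability. Together with list decoding, this lets us grow the table from a small part of it. The proof appears in Section~\ref{sec:hit}.

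\subsection{Related Work}

\paragraph{Hardness versus randomness.}
The alternative between hitting a dense set and learning a function goes back to Impagliazzo and Wigderson~\cite{IW}. Chen and Tell~\cite{CT} apply it to the intermediate values of a computation. The closest work to ours is~\cite{CLORS}, which applies it to a computation that searches for a prime. There the hitting set is larger than the computation, and the argument moves on to a larger input length, which is why only infinitely many lengths are covered. Our hitting set is smaller than the computation. We can therefore decide exactly whether it contains a prime, and stay at one length.

Our list $H(f)$ and the predict-then-decode procedure follow Ta-Shma, Zuckerman and Safra~\cite{TZS} and Shaltiel and Umans~\cite{SU}. The predictor combines Yao's hybrid argument~\cite{Yao} with Hadamard decoding as in Goldreich and Levin~\cite{GL}. We prove the version we need in full.

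\paragraph{Merlin--Arthur protocols and prime counting.}
Low-degree polynomials certify large sums with a quadratic saving, as shown by Aaronson and Wigderson~\cite{AW} and Williams~\cite{Wil}, and by Nederlof~\cite{Ned} for a coefficient of a product. Lemmas~\ref{lem:coef} and~\ref{lem:circ} use the algebra of these protocols, with Theorem~\ref{thm:sum} taking the place of the prover. For primes we use Heath-Brown's identity~\cite{HB}. We also round logarithms to turn Dirichlet convolution into polynomial multiplication, as do Hirsch, Kessler and Mendlovic~\cite{HKM}.

\section{Preliminaries}\label{sec:prelim}

Logarithms are to base $2$, and algorithms run on a random-access machine that can sample uniformly from a finite range. We assume that $N$ is sufficiently large; smaller lengths are handled by exhaustive search.

Let $\alpha=1/3$, except in the proof of Theorem~\ref{thm:formula}, where $\alpha=1/2$. Set
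\[
d=\lceil N^{1/3}\rceil,\qquad b=2^{\lceil\alpha N/d\rceil},\qquad S=b^d,\qquad n=\log S,\qquad h=2^db .
\]
A prime $q$ is \emph{admissible} if $4^db\le q\le2\cdot4^db$, and $\F$ denotes $\F_q$ for an admissible $q$. Thus
\[
2^{\alpha N}\le S\le2^{\alpha N+d},\qquad q=2^{\Theta(N^{2/3})},\qquad q^d=O^*(S),\qquad h/q\le2^{-d}.
\]
In particular, $O^*(\cdot)$ absorbs factors $q^{O(1)}$ and $N^{O(d)}$. The first $N$ admissible primes can be found in time $O^*(1)$. The residues modulo these primes determine any integer of absolute value $2^{O(N)}$.

For $m\le d+2$, we can convert between the table of a function on $\F^m$ and its polynomial with individual degrees below $q$ in time $O^*(q^m)$, by treating one variable at a time. Two distinct polynomials of total degree at most $h$ agree on at most an $h/q$ fraction of the points.

Let $\ell=\lceil\log q\rceil$. We identify $a\in\F$ with its $\ell$-bit binary representation, and write $\langle a,\rho\rangle$ for its inner product modulo $2$ with $\rho\in\{0,1\}^\ell$. The standard basis of $\F^d$ is $e_1,\dots,e_d$.

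\begin{definition}[The list $H(f)$]
For $f:\F^d\to\F$, $j\in[d]$, $x\in\F^d$, $\rho\in\{0,1\}^\ell$ and $0\le i\le N$, define the $i$-bit string
\[
w_i(j,x,\rho)=\bigl(\langle f(x-(i-1)e_j),\rho\rangle,\ \dots,\ \langle f(x-e_j),\rho\rangle,\ \langle f(x),\rho\rangle\bigr).
\]
The list $H(f)$ consists of the strings $w_N(j,x,\rho)$, in lexicographic order of $(j,x,\rho)$.
\end{definition}

The list has $dq^d2^\ell=O^*(S)$ entries. Given the table of $f$, we can find its first entry in $Q$, or see that there is none, deterministically in time $O^*(S)$.

The next lemma is the principle that lets~\cite{GGMW,BKKS} query a PD algorithm adaptively.

\begin{lemma}\label{lem:adaptive}
Consider a deterministic algorithm that makes at most $m$ adaptive calls to PD subroutines, each with error $\gamma$ and fresh coins. With probability at least $1-m\gamma$, its execution coincides with the \emph{ideal} execution, in which every call returns its canonical output.
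\end{lemma}

\begin{proof}
The ideal execution is fixed by the input. The real execution first departs from it only when one of its at most $m$ calls is answered non-canonically. Apply a union bound.
\end{proof}

Whenever a call that resolves a value returns an element of $Q$, the calling algorithm outputs that element and halts. By Lemma~\ref{lem:adaptive}, a value that is computed from $2^{o(N)}$ such calls is again resolved. Time bounds are enforced by a clock, so it suffices to verify them for ideal executions.

\section{Fast Summation via Hit Testing}

In this section we prove Theorem~\ref{thm:sum}, assuming Theorem~\ref{thm:hit}, and apply it to two kinds of integer sums.

\begin{proof}[Proof of Theorem~\ref{thm:sum}]
If $0^N\in Q$, output it. Otherwise list $\F^d$ as $y_1,\dots,y_K$, where $K=q^d$. For $0\le k\le K$ define
\[
f_k=\sum_{i\le k}G(\cdot,y_i),\qquad
F(k)=\begin{cases}1&\text{if $f_k$ hits $Q$,}\\0&\text{otherwise.}\end{cases}
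\]
Each $f_k$ has total degree at most $h$. Also $F(0)=0$, because every entry of $H(f_0)$ is $0^N$.

To evaluate $f_k(x)$, compute the row $G(x,\cdot)$ and add its first $k$ entries, in time $O^*(S)$. Theorem~\ref{thm:hit} therefore gives a PD subroutine, with error $2^{-N}$ and running time $O^*(S)$, that on input $k$ returns $F(k)$, together with the table of $f_k$ if $F(k)=0$. Use it as follows.
\begin{enumerate}
\item If $F(K)=0$, output the table of $f_K$ and halt.
\item Set $l=0$ and $r=K$. While $r>l+1$, let $k=\lfloor(l+r)/2\rfloor$, and set $l=k$ if $F(k)=0$ and $r=k$ otherwise.
\item Obtain the table of $f_l$ from the subroutine. Add the column $G(\cdot,y_{l+1})$ to get the table of $f_{l+1}$, and output the first entry of $H(f_{l+1})$ that lies in $Q$.
\end{enumerate}
In the ideal execution, step 2 maintains $F(l)=0$ and $F(r)=1$, and ends with $r=l+1$. Hence in step 3 the subroutine does return the table of $f_l$, and $H(f_{l+1})$ does contain an element of $Q$. There are $O(\log K)=O(N)$ calls, and Lemma~\ref{lem:adaptive} completes the proof.
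\end{proof}

We apply the theorem to functions of the form
\begin{equation}\label{eq:form}
G(x,y)=\omega(y)\cdot\Phi\bigl(T_1(x,y),\dots,T_m(x,y)\bigr).
\end{equation}
Here $m\le\poly(N)$, the functions $\omega$ and $\Phi$ are computable in time $\poly(N)$, and each $T_i$ is an explicitly given polynomial with $O^*(S)$ monomials and individual degrees below $q$. Rows and columns of such a function take time $O^*(S)$. Indeed, substitute the fixed argument into each $T_i$, convert the resulting polynomial in $d$ variables to a table, and apply $\Phi$ and $\omega$ entry by entry. So only the degree of the columns needs to be checked.

\begin{lemma}\label{lem:coef}
Let $A_1,\dots,A_r\in\mathbb Z[z]$, with $r\le8$, be given polynomials. Suppose each has degree below $S^2$ and at most $S$ nonzero coefficients, of absolute value at most $S$. Then any given coefficient of $A_1\cdots A_r$ can be resolved in time $O^*(S)$.
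\end{lemma}

\begin{proof}
The coefficient has absolute value $2^{O(N)}$, so it suffices to resolve it modulo an admissible prime. Write each exponent in $A_i$ with $2d$ digits in base $b$. This defines a polynomial $T_i(x,y)$ with individual degrees below $b$, which becomes $A_i$ under the substitution
\[
y_j=z^{b^{j-1}},\qquad x_j=z^{b^{d+j-1}}\qquad(j\in[d]).
\]
The product $T=T_1\cdots T_r$ has individual degrees below $8b<q-1$, and total degree at most $8db\le h$ in $x$.

The coefficient of $z^t$ in $A_1\cdots A_r$ is the sum of the coefficients of $T$ over the exponent vectors $\nu\in\{0,\dots,8b-1\}^{2d}$ with $\sum_j\nu_jb^{j-1}=t$. The values $\nu_1,\dots,\nu_{j-1}$ determine $\nu_j$ modulo $b$. So there are at most $8^{2d}=O^*(1)$ such vectors, and they are easy to list.

Fix one of them. Let $\omega(y)=(-1)^d\prod_{j\le d}y_j^{-\nu_j}$ if no $y_j$ is zero, and $\omega(y)=0$ otherwise. For an integer $u$ with $|u|<q-1$, the sum $\sum_{a\in\F\setminus\{0\}}a^u$ is $-1$ if $u=0$ and $0$ otherwise. Hence $\sum_y\omega(y)T(x,y)$ is the coefficient of $y_1^{\nu_1}\cdots y_d^{\nu_d}$ in $T$, viewed as a polynomial in $x$. The function $\omega(y)T(x,y)$ has the form~\eqref{eq:form}, so Theorem~\ref{thm:sum} resolves the table of this polynomial. Interpolation then gives the required coefficient.
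\end{proof}

\begin{lemma}\label{lem:circ}
Let $g:\{0,1\}^{2n}\to\{0,\dots,2^N-1\}$ be given by a circuit of size $\poly(N)$ and depth at most $d/2$, with binary AND gates and NOT gates. Let $a_1,\dots,a_r:\{0,1\}^{2n}\to\{-1,0,1\}$, with $0\le r\le5$, each depend on at most $n$ consecutive bits and be given by a table indexed by those bits. Then $\sum_\xi g(\xi)\prod_ia_i(\xi)$ can be resolved in time $O^*(S)$.
\end{lemma}

\begin{proof}
Again it suffices to work modulo an admissible prime. Group the $2n$ bits into $2d$ consecutive digits in $\Sigma=\{0,\dots,b-1\}\subset\F$, so that $\xi$ becomes a pair $(x,y)\in\Sigma^d\times\Sigma^d$.

On $\Sigma$, each bit of a digit agrees with a univariate polynomial of degree below $b$. Feed these polynomials to the circuit, replacing AND by multiplication and NOT by $u\mapsto1-u$, and add the outputs weighted by powers of $2$. The result agrees with $g$ on $\Sigma^{2d}$ and has total degree at most $2^{d/2}b$. It can be evaluated gate by gate from the values of the bit polynomials.

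Each $a_i$ depends on at most $d+1$ digits. Interpolation gives, in time $O^*(S)$, a polynomial that agrees with $a_i$ on $\Sigma^{2d}$, has at most $b^{d+1}=O^*(S)$ monomials, and has total degree at most $(d+1)b$.

Let $G$ be the product of the polynomials for $g,a_1,\dots,a_r$ and the indicator $\omega(y)$ of $y\in\Sigma^d$. It has the form~\eqref{eq:form}, and its columns have degree at most $(2^{d/2}+5(d+1))b\le h$. Resolve the table of $\sum_yG(\cdot,y)$ by Theorem~\ref{thm:sum}, and add its entries over $x\in\Sigma^d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
Take $\alpha=1/2$, so that $2n\ge N$, and let $Q$ be the set of satisfying assignments. A formula of size $N^c$ can be rebalanced in polynomial time to depth $O(\log N)$~\cite{Spira}. By Lemma~\ref{lem:circ}, with the surplus input bits required to be zero, we can resolve the number of satisfying assignments with any given prefix. Fix the variables one at a time, choosing $0$ whenever this keeps the count positive.
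\end{proof}

\section{PD Construction of Primes}

In this section we prove Theorem~\ref{thm:main}. Let $Q$ be the set of primes in $[2^{N-1},2^N)$. It is dense by the prime number theorem and~\cite{AKS}. Recall that $\alpha=1/3$, so $S^3\ge2^N$.

Let $\mu$ be the M\"obius function and $\one$ the constant function $1$. We tabulate $\mu$ on $[1,S)$ by a sieve, in time $O^*(S)$. By the divisor bound~\cite[Theorem 317]{HW}, there is an explicit integer $D=2^{O(N/\log N)}$ such that, for each $r\le6$, every positive integer up to $2^{N+1}$ has at most $D$ ordered factorizations into $r$ factors.

\begin{definition}[Box sums]
A \emph{box} consists of $r\le6$ integer intervals $I_i\subseteq[2^{k_i},2^{k_i+1})$, with $0\le k_i<N$, and weights $a_i\in\{\mu,\one\}$. The weight $a_i=\mu$ is allowed only when $k_i<n$. For an integer $1\le Y<2^N$, the \emph{box sum} is
\[
Z(Y)=\sum_{\substack{m_1\in I_1,\dots,m_r\in I_r\\ m_1\cdots m_r\le Y}}a_1(m_1)\cdots a_r(m_r).
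\]
\end{definition}

We estimate box sums in two scenarios, according to whether all the factors $m_i$ are smaller than $S$. We then reduce prime counting to box sums.

\subsection{Scenario One}

Here all the factors are small. We round their logarithms, so that the condition on the product becomes a condition on a sum.

\begin{lemma}\label{lem:short}
If $k_i<n$ for all $i$, then in time $O^*(S)$ we can resolve an integer $Z'(Y)$, determined by the box and $Y$, with $|Z'(Y)-Z(Y)|\le43NSD$.
\end{lemma}

\begin{proof}
Let $P=\lfloor S^2/(2N)\rfloor$. Fix a deterministic $\poly(N)$-time procedure that maps each integer $1\le m<2^N$ to a nonnegative integer $\lambda(m)$ with $|\lambda(m)-P\log m|\le1$. Note that $\lambda(m)<S^2$. Define $Z'(Y)$ in the same way as $Z(Y)$, but with the condition $m_1\cdots m_r\le Y$ replaced by $\sum_i\lambda(m_i)\le\lambda(Y)$.

The two conditions can disagree only if $|P\log(m_1\cdots m_r/Y)|\le7$. In that case
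\[
|m_1\cdots m_r-Y|\le7Y/P\le21NS .
\]
At most $43NS$ integers lie in this range, and each is the product of at most $D$ tuples. This proves the error bound.

Let $A_i(z)=\sum_{m\in I_i}a_i(m)z^{\lambda(m)}$. Since $\lambda(Y)<S^2$, the number $Z'(Y)$ is the coefficient of $z^{\lambda(Y)}$ in
\[
A_1(z)\cdots A_r(z)\sum_{u=0}^{S^2-1}z^u
=A_1(z)\cdots A_r(z)\Bigl(\sum_{u=0}^{S-1}z^u\Bigr)\Bigl(\sum_{u=0}^{S-1}z^{uS}\Bigr).
\]
The right side has at most eight factors, each meeting the conditions of Lemma~\ref{lem:coef}.
\end{proof}

\subsection{Scenario Two}

Here some factor is at least $S$. It has weight $\one$, so we can sum over it in closed form, which leaves at most $S^2$ terms.

\begin{lemma}\label{lem:long}
If $k_i\ge n$ for some $i$, then $Z(Y)$ can be resolved in time $O^*(S)$.
\end{lemma}

\begin{proof}
Reorder the factors so that $k_r\ge n$, and hence $a_r=\one$. If $k_1+\dots+k_{r-1}\ge2n$, then every product in the box is at least $S^3>Y$, and $Z(Y)=0$.

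Otherwise write $m_i=2^{k_i}+\xi_i$ for $i<r$, where $\xi_i$ has $k_i$ bits. Concatenate $\xi_1,\dots,\xi_{r-1}$ and pad them to a string $\xi\in\{0,1\}^{2n}$. Put $g(\xi)=0$ if a padding bit is nonzero or if $m_i\notin I_i$ for some $i<r$. Otherwise put
\[
g(\xi)=\bigl|\{m\in I_r:\ m\le\lfloor Y/(m_1\cdots m_{r-1})\rfloor\}\bigr| .
\]
Then $Z(Y)=\sum_\xi g(\xi)\prod_{i<r}a_i(m_i)$.

Computing $g$ takes a constant number of multiplications, divisions, subtractions and comparisons of $O(N)$-bit integers. These operations have circuits of polynomial size and depth $O(\log N)$ that can be constructed in polynomial time~\cite{BCH}. Factors with $a_i=\one$ can be dropped, and each factor with $a_i=\mu$ depends on $k_i<n$ consecutive bits of $\xi$. So Lemma~\ref{lem:circ} applies.
\end{proof}

\subsection{Concluding the Proof of Theorem~\ref{thm:main}}

Let $\Lambda(m)=\log p$ if $m>1$ is a power of a prime $p$, and $\Lambda(m)=0$ otherwise. Write $*$ for Dirichlet convolution and $\delta$ for its identity, so that $\one*\Lambda=\log$. Let $M(m)=\mu(m)$ for $m<S$, and $M(m)=0$ otherwise.

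The function $\delta-M*\one$ vanishes on $[1,S)$, so its third convolution power vanishes on $[1,S^3)$. Expanding that power and convolving with $\Lambda$ gives Heath-Brown's identity~\cite{HB}:
\begin{equation}\label{eq:hb}
\Lambda=3\,M*\log\;-\;3\,M*M*\one*\log\;+\;M*M*M*\one*\one*\log\qquad\text{on }[1,2^N).
\end{equation}

\paragraph{Reduction to box sums.}
Let $W=700D$. Define $\widetilde\Lambda$ as the right side of~\eqref{eq:hb} with $\log m$ replaced by
\begin{equation}\label{eq:round}
\frac{\lfloor W\log m\rfloor}{W}=\frac1W\,\bigl|\{t\in[WN]:\ m^W\ge2^t\}\bigr|\qquad(1\le m<2^N).
\end{equation}
Each logarithm changes by at most $1/W$. Therefore
\begin{equation}\label{eq:close}
|\widetilde\Lambda(m)-\Lambda(m)|\le7D/W=1/100\qquad(1\le m<2^N).
\end{equation}

For fixed $t$, the condition $m^W\ge2^t$ defines an interval, whose endpoint can be found in time $\poly(N,W)=2^{o(N)}$. Substitute~\eqref{eq:round} into the three terms, and split the range of each factor into dyadic intervals. This expresses $W\sum_{m\le Y}\widetilde\Lambda(m)$, for every $Y<2^N$, as a combination of at most $3WN^7$ box sums with coefficients in $\{3,-3,1\}$.

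In this combination, replace each box sum of Scenario One by $Z'(Y)$, and divide by $W$. Call the result $\Psi(Y)$. It is a fixed function of $Y$. By Lemmas~\ref{lem:short} and~\ref{lem:long} it can be resolved in time $2^{N/3+o(N)}$, and
\begin{equation}\label{eq:psi}
\Bigl|\Psi(Y)-\sum_{m\le Y}\widetilde\Lambda(m)\Bigr|\le E,\qquad\text{where }E=9N^7\cdot43NSD=2^{N/3+o(N)}.
\end{equation}

\paragraph{Locating a prime.}
Call an integer interval $J=(Y_1,Y_2]$ \emph{heavy} if $\Psi(Y_2)-\Psi(Y_1)\ge|J|/2$. By the prime number theorem, the average of $\Lambda$ on $[2^{N-1},2^N)$ tends to $\log e>1.4$. So this interval is heavy, by~\eqref{eq:close} and~\eqref{eq:psi}. At least one half of a heavy interval is heavy.

Let $L$ be the least power of two that is at least $8E$. Starting from $[2^{N-1},2^N)$, the algorithm repeatedly passes to the first heavy half, until it reaches a heavy interval $J$ of length $L$. It then tests the integers of $J$ in order and outputs the first prime.

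To see that $J$ contains a prime, note that
\[
\sum_{m\in J}\Lambda(m)\ge L/2-2E-L/100>L/5 .
\]
For $k\ge2$, distinct $k$-th powers in $[2^{N-1},2^N)$ differ by at least $2^{(N-1)/2}>L$. Hence $J$ contains at most one $k$-th power for each $k\le N$, and proper prime powers contribute at most $N^2<L/5$ to the sum. The rest of the sum comes from primes.

The ideal execution thus ends with an element of $Q$, either returned by one of the calls or found in $J$. Define $p_N$ to be this element. The running time is $2^{N/3+o(N)}$. There are $2^{o(N)}$ calls to Hit Testing in total, so by Lemma~\ref{lem:adaptive} the output is $p_N$ with probability $1-2^{-N+o(N)}$. \qed

\section{Hit Testing Algorithm}\label{sec:hit}

It remains to prove Theorem~\ref{thm:hit}. Recall that $|Q|\ge2^N/N^c$, and set $\epsilon=N^{-2c-2}$. We write $Q(\cdot)$ for the indicator function of $Q$. The first step is to obtain a predictor.

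\begin{lemma}[Prediction]\label{lem:pred}
There is a randomized algorithm $R:\F^{N-1}\to\F$, running in time $O^*(1)$, with the following property. If $f:\F^d\to\F$ does not hit $Q$, then for every $j\in[d]$,
\[
\Pr_{x\in\F^d,\,R}\Bigl[R\bigl(f(x-(N-1)e_j),\dots,f(x-e_j)\bigr)=f(x)\Bigr]\ge\epsilon .
\]
\end{lemma}

\begin{proof}
The algorithm picks $i\in[N]$ and $u\in\{0,1\}^{N-i}$ uniformly. For $\rho\in\{0,1\}^\ell$, let $w(\rho)$ be the string of inner products of $\rho$ with the last $i-1$ inputs. The algorithm computes
\[
\Gamma(\rho)=\tfrac12\bigl(Q(w(\rho)1u)-Q(w(\rho)0u)\bigr),\qquad
\widehat\Gamma(a)=\E_\rho\bigl[(-1)^{\langle a,\rho\rangle}\Gamma(\rho)\bigr]
\]
for all $\rho$ and $a$. By Parseval's identity, $\sum_a\widehat\Gamma(a)^2\le1$. The algorithm outputs each $a\in\F$ with probability $\widehat\Gamma(a)^2$, and outputs $0$ with the remaining probability.

Fix $j$. For $0\le i\le N$, let $\pi_i$ be the probability that $w_i(j,x,\rho)u\in Q$, for uniform $x$, $\rho$ and $u\in\{0,1\}^{N-i}$. Then $\pi_0\ge N^{-c}$, and $\pi_N=0$ because $f$ does not hit $Q$.

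On the input in the statement we have $w(\rho)=w_{i-1}(j,x-e_j,\rho)$. For either value of a bit $\beta$,
\[
(-1)^\beta\,\Gamma(\rho)=\tfrac12\bigl(Q(w(\rho)0u)+Q(w(\rho)1u)\bigr)-Q(w(\rho)\beta u).
\]
Take $\beta=\langle f(x),\rho\rangle$ and average over $x$, $\rho$ and $u$. Since $x-e_j$ is uniform, this gives $\E_{x,u}\widehat\Gamma(f(x))=\pi_{i-1}-\pi_i$. Averaging over $i$ as well gives $\pi_0/N$. By Jensen's inequality, the success probability is at least
\[
\E\bigl[\widehat\Gamma(f(x))^2\bigr]\ge(\pi_0/N)^2\ge\epsilon . \qedhere
\]
\end{proof}

We correct the predictions using the list decoder of Sudan, Trevisan and Vadhan.

\begin{theorem}[\cite{STV}]\label{thm:stv}
There are a constant $c_0$ and a randomized algorithm with the following property. Given $h$, a number $\eta>c_0\sqrt{h/q}$, and oracle access to $\phi:\F^m\to\F$, it outputs a list of randomized oracle machines. The algorithm and the machines run in time $\poly(m,q,1/\eta)$. Let $p$ be any polynomial of total degree at most $h$ that agrees with $\phi$ on at least an $\eta$ fraction of $\F^m$. Then with probability at least $2/3$, some listed machine, given oracle $\phi$, computes $p$ with success probability at least $2/3$ at every point.
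\end{theorem}

\begin{corollary}\label{cor:list}
Given the table of $\phi:\F^m\to\F$, where $m\le d+2$, we can produce in time $O^*(q^m)$ a list of $O^*(1)$ polynomials of total degree at most $h$. Any fixed polynomial of total degree at most $h$ that agrees with $\phi$ on at least an $\epsilon/4$ fraction of the points is listed with probability at least $1-2^{-N}$.
\end{corollary}

\begin{proof}
Since $h/q\le2^{-d}$, Theorem~\ref{thm:stv} applies with $\eta=\epsilon/4$. Run its algorithm $O(N)$ times. Tabulate each resulting machine, taking the most frequent answer in $O(N)$ runs at each of the $q^m=2^{O(N)}$ points. Interpolate the tables, and discard those of total degree above $h$.
\end{proof}

\begin{lemma}[Reconstruction]\label{lem:learn}
There is a randomized algorithm that, given query access to a polynomial $f:\F^d\to\F$ of total degree at most $h$, makes $O^*(1)$ queries, runs in time $O^*(S)$, and either aborts or outputs a table. Moreover:
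\begin{enumerate}
\item[(i)] for every such $f$, it outputs a table other than that of $f$ with probability at most $2^{-2N}$;
\item[(ii)] if $f$ does not hit $Q$, it outputs the table of $f$ with probability at least $1/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Pick $v_0,v_1,v_2\in\F^d$ uniformly and independently. For $s\in\F^2$ and $x\in\F^d$, let
\[
\sigma(s)=v_0+s_1v_1+s_2v_2,\qquad g(s,x)=f(\sigma(s)+x).
\]
The polynomial $g$ has total degree at most $h$, and one query to $f$ evaluates it at any point. For $0\le j\le d$ and $t\in\F^{d-j}$, the \emph{slice} $g_t$ is the polynomial in $(s,x_1,\dots,x_j)$ obtained by fixing $(x_{j+1},\dots,x_d)=t$.

Let $B=\{1,\dots,N-1\}\subset\F$. The algorithm works in stages $j=0,\dots,d$, and stage $j$ produces the tables of $g_t$ for all $t\in B^{d-j}$. Stage $0$ does this by direct queries.

In stage $j\ge1$, fix $t\in B^{d-j}$. The slices $g_{(a,t)}$ with $a\in B$ are known from the previous stage. For $a=N,N+1,\dots,q$ in turn, we obtain $g_{(a,t)}$ by the following \emph{step}.
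\begin{enumerate}
\item At each point of $\F^{j+1}$, apply $R$ with fresh coins to the values of $g_{(a-N+1,t)},\dots,g_{(a-1,t)}$ at that point. Call the resulting table $\phi$.
\item Apply Corollary~\ref{cor:list} to $\phi$.
\item Query $g_{(a,t)}$ at $N$ fresh uniform points. Accept the first listed polynomial that agrees with all the answers, and abort if there is none.
\end{enumerate}
The $q$ slices $g_{(a,t)}$ together form $g_t$. After stage $d$ we have the table of $g$, and we output the table of $f(x)=g(0,x-v_0)$.

\emph{Cost.} There are at most $dqN^d=O^*(1)$ steps, each taking time $O^*(q^{d+1})=O^*(S)$ and making $N$ queries. Stage $0$ makes at most $q^2N^d=O^*(1)$ queries.

\emph{Proof of (i).} A listed polynomial other than the true slice passes item 3 with probability at most $(h/q)^N\le2^{-dN}$. There are $O^*(1)$ listed polynomials over all steps. So with probability at least $1-2^{-2N}$, every accepted slice is correct.

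\emph{Proof of (ii).} Let $\theta_j(z)$ be the probability that $R$ outputs $f(z)$ on input $f(z-(N-1)e_j),\dots,f(z-e_j)$. By Lemma~\ref{lem:pred}, its average over $z\in\F^d$ is at least $\epsilon$. Consider the step $(j,t,a)$. If the earlier slices are correct, the expected fraction of points at which $\phi$ agrees with $g_{(a,t)}$ is
\[
A=\E_{s\in\F^2}\bigl[\kappa(\sigma(s))\bigr],\qquad\text{where}\quad
\kappa(z)=\E_{x'\in\F^{j-1}}\bigl[\theta_j\bigl(z+(x',a,t)\bigr)\bigr].
\]
The function $\kappa$ does not depend on $v_0,v_1,v_2$. It takes values in $[0,1]$ and has mean at least $\epsilon$. The $q^2$ points $\sigma(s)$ are uniform and pairwise independent, so Chebyshev's inequality gives $\Pr[A<\epsilon/2]\le4/(\epsilon^2q^2)$. By a union bound, $A\ge\epsilon/2$ holds for all steps except with probability
\[
\frac{4dN^d}{\epsilon^2q}=o(1).
\]
Here we used $N^d=2^{O(N^{1/3}\log N)}$ and $q=2^{\Theta(N^{2/3})}$.

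Fix $v_0,v_1,v_2$ for which this holds, and consider a step whose earlier slices are correct. It makes at least $q^2$ independent predictions. By Hoeffding's inequality, $\phi$ has agreement at least $\epsilon/4$ with the true slice, except with probability $\exp(-\epsilon^2q^2/8)$. In that case the true slice is listed except with probability $2^{-N}$, and it always passes item 3. A union bound over the $O^*(1)$ steps, together with the bound on wrong slices from (i), shows that the algorithm outputs the table of $f$ with probability $1-o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hit}]
Run the algorithm of Lemma~\ref{lem:learn} independently $2N$ times. If every run aborts, output ``hit''. Otherwise take the first table produced and scan the list it generates. Output ``hit'' if the list contains an element of $Q$, and output the table if it does not.

Except with probability $2N\cdot2^{-2N}$, every table produced is that of $f$. Suppose this is so. If $f$ hits $Q$, the output is ``hit'' whether or not a table was produced. If $f$ does not hit $Q$, the output is the table of $f$ unless all runs abort. The probability that no run outputs the table of $f$ is at most $2^{-2N}$. The total error is thus at most $(2N+1)2^{-2N}\le2^{-N}$.
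\end{proof}

\begin{remark}
Every use of Theorem~\ref{thm:sum} can be replaced by a deterministic computation of length $O^*(S^2)$. So this theorem alone cannot take the exponent below $1/4$ without also breaking the deterministic barrier. We leave open whether $1/4$ can be attained, and whether primes of every length have a PD construction in time $2^{o(N)}$.
\end{remark}

\end{document}
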